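\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\hj}{\hat\jmath}
\newcommand{\tL}{\widetilde L}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title{The two-point function of stationary exclusion processes\\ at an inflection point of the flux}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study one-dimensional exclusion processes with local jump rates and Bernoulli invariant measures. The KPZ scaling form of the two-point function, established for TASEP by Baik, Ferrari and P\'ech\'e, degenerates at densities where the second derivative of the flux vanishes. There the diffusivity was predicted in 1992 to grow like $(\log t)^{1/2}$, while the known bounds, in the Laplace sense, were $\log\log t$ and $\log t$. We prove the prediction in real time, with its constant, for every model in the class and at fixed asymmetry. We also show that on this superdiffusive scale the two-point function converges weakly to a Gaussian, and that the density field converges to an Ornstein--Uhlenbeck process.
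\end{abstract}

\section{Introduction and result}

An exclusion process with speed change is a Markov process on $\{0,1\}^\Z$ with generator
\[
LF(\eta)=\sum_{x\in\Z} r(\tau_x\eta)\,\big[F(\eta^{x,x+1})-F(\eta)\big].
\]
Here $\tau_x$ is the shift, $\eta^{x,x+1}$ is $\eta$ with the values at $x$ and $x+1$ exchanged, and the rate $r\ge0$ depends on finitely many coordinates. We make two standing assumptions:
\begin{itemize}
\item $r(\eta)+r(\eta^{0,1})>0$ whenever $\eta_0\neq\eta_1$;
\item the Bernoulli product measures $\nu_\rho$ are invariant.
\end{itemize}
TASEP is the case $r=\eta_0(1-\eta_1)$. The \emph{flux} is the polynomial $j(\rho)=\EE_{\nu_\rho}[r(\eta)(\eta_0-\eta_1)]$.

Fix $\rho\in(0,1)$, start the process from $\nu_\rho$, and put $\chi=\rho(1-\rho)$ and $c=j'(\rho)$. The two-point function
\[
S(x,t)=\mathrm{Cov}\big(\eta_x(t),\eta_0(0)\big)
\]
has total mass $\chi$ and is centred at $ct$. Its spread is measured by
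\[
\sigma^2(t)=\frac1\chi\sum_{x}(x-ct)^2S(x,t).
\]

Van Beijeren, Kutner and Spohn~\cite{BKS85} predicted that $S$ spreads over a distance of order $(|j''(\rho)|\,t)^{2/3}$, and Pr\"ahofer and Spohn~\cite{PS04} identified the scaling function. For TASEP, weak convergence to this function was proved by Baik, Ferrari and P\'ech\'e~\cite{BFP}, building on~\cite{FS06}. For ASEP it follows from~\cite{Agg18,LS23}.

The flux of those two models is a parabola. In general $j''$ has zeros, and at a zero the KPZ prediction says nothing. The leading nonlinearity is then cubic, and it is marginal in one dimension. Devillard and Spohn~\cite{DS92} and Paczuski, Barma, Majumdar and Hwa~\cite{PBMH92} argued that the diffusivity $\sigma^2(t)/2t$ then grows like $(\log t)^{1/2}$. To our knowledge the best rigorous result is that of Quastel and Valk\'o~\cite{QV13}: in the sense of Laplace transforms, the diffusivity lies between multiples of $\log\log t$ and $\log t$.

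We determine the exact asymptotics and the scaling limit. From now on we assume
\begin{equation}\label{eq:infl}
j''(\rho)=0,\qquad j'''(\rho)\neq0,
\end{equation}
and we set
\begin{equation}\label{eq:Ddef}
\sD(t)=\chi\,|j'''(\rho)|\left(\frac{\log t}{12\sqrt3\,\pi}\right)^{1/2}.
\end{equation}

\begin{theorem}\label{thm:main}
As $t\to\infty$,
\begin{equation}\label{eq:var}
\sigma^2(t)=2t\,\sD(t)\,(1+o(1)),
\end{equation}
and, uniformly for $\kappa$ in compact subsets of $\R$,
\begin{equation}\label{eq:gauss}
\sum_{x}S(x,t)\exp\left(-i\kappa\,\frac{x-ct}{\sqrt{t\sD(t)}}\right)\longrightarrow\chi\,e^{-\kappa^2}.
\end{equation}
\end{theorem}

The left side of~\eqref{eq:gauss} is bounded by $\chi$. Fourier inversion therefore gives convergence in the sense used in~\cite{BFP}.

\begin{cor}
For every Schwartz function $F$,
\[
\lim_{t\to\infty}\sum_x S(x,t)\,F\left(\frac{x-ct}{\sqrt{t\sD(t)}}\right)=\chi\int_\R F(w)\,\frac{e^{-w^2/4}}{\sqrt{4\pi}}\,dw .
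\]
\end{cor}

The whole density field becomes Gaussian on this scale. Let $M=\sqrt{T\sD(T)}$ and
\[
Y^T_s(a)=\frac1{\sqrt{\chi M}}\sum_x a\left(\frac{x-cTs}{M}\right)\big(\eta_x(Ts)-\rho\big).
\]

\begin{theorem}\label{thm:field}
As $T\to\infty$, the finite-dimensional distributions of $Y^T_s(a)$, with $s\geq0$ and $a$ Schwartz, converge to those of the stationary solution of $\partial_sY=\partial_x^2Y+\sqrt2\,\partial_x\xi$, where $\xi$ is space-time white noise.
\end{theorem}

For an example, let particles jump only to the right, from $x$ to an empty site $x+1$, at rate $1+\eta_{x-1}+\eta_{x+2}$. The sum $\sum_x(\eta_x-\eta_{x+1})(1+\eta_{x-1}+\eta_{x+2})$ telescopes, so the Bernoulli measures are invariant. The flux is $\rho(1-\rho)(1+2\rho)$, and~\eqref{eq:infl} holds at $\rho=1/6$.

We assume no weak asymmetry, attractiveness or exact solvability. The limit depends on the rates only through $j'(\rho)$ and $j'''(\rho)$. We do not address pointwise convergence of $S$.

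The closest earlier results concern dimension two, where the quadratic nonlinearity is marginal. Yau~\cite{Yau04} found the exponent of the $(\log t)^{2/3}$ law for ASEP. Gaussian limits were proved for stochastic Burgers equations in~\cite{CMT25,CKM26} and, recently, for ASEP in~\cite{Mou26}.

Several ingredients below come from earlier work. The resolvent approach to superdiffusivity is that of~\cite{LQSY04,QV13}. Slowly varying cutoffs in the degree go back to~\cite{LY97,SVY00}. Adding a corrector to a slowly varying function is the two-scale expansion of homogenization, which was applied scale by scale to a diffusion in a critical random drift in~\cite{CMOW,ABK24}. What is new here is the way the correctors are obtained and used. We cut them out of the exact resolvent. We then pair the process with its time reversal, so that the contributions of all scales telescope.

\section{Setting and strategy of the proof}

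We write $A\lesssim B$ for $A\le CB$, where $C$ depends only on $r$ and $\rho$ and may change from line to line. Integer parts are omitted.

\subsection{Kernels}

Let $\zeta_x=(\eta_x-\rho)/\sqrt\chi$ and $\zeta_B=\prod_{x\in B}\zeta_x$. A \emph{kernel} is a function $h$ on finite non-empty subsets of $\Z$. It represents the formal sum $\sum_Bh(B)\zeta_B$. Its part of \emph{degree} $n$, denoted $h_n$, is its restriction to $|B|=n$. It is \emph{local} if it is supported on sets of bounded diameter.

Let $\HH_k$ be the Hilbert space of kernels with $h(B+1)=e^{-ik}h(B)$ and inner product $\la f,h\ra=\sum_B\overline{f(B)}h(B)$. In inner products and norms, sums are taken modulo translations.

An \emph{edge} $e=(x,B)$, with $x,x+1\notin B$, joins $B\cup\{x\}$ to $B\cup\{x+1\}$. We also call it a move. Put
\[
\nabla h(e)=h(B\cup\{x+1\})-h(B\cup\{x\}),\qquad \cE(f,h)=\sum_e\overline{\nabla f(e)}\,\nabla h(e),\qquad \cE(h)=\cE(h,h).
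\]
We write $\cE(h;A)$ and $\|h;A\|$ for the energy and the norm restricted to a family $A$ of sets.

The following facts are standard, see~\cite{KLO12,QV13}. The process induces a contraction semigroup $P_t$ on $\HH_k$, and local kernels form a core for its generator $L$. The adjoint $L^*$ is the generator with rate $r(\eta^{0,1})$. It satisfies the same assumptions and has flux $-j$. We have $-\mathrm{Re}\la h,Lh\ra\asymp\cE(h)$. Finally,
\begin{equation}\label{eq:SF}
\sum_xS(x,t)e^{-ikx}=\chi\,\la e_k,P_te_k\ra ,
\end{equation}
where $e_k$ is the kernel of degree one with $e_k(\{x\})=e^{-ikx}$.

The normalized current
\[
\hj_x=r(\tau_x\eta)(\zeta_x-\zeta_{x+1})=\sum_C\hj(C-x)\zeta_C
\]
depends only on an interval $W_x=W_0+x$, which we call a \emph{window}. Let $C_0$ be the length of a window. A direct computation gives
\begin{equation}\label{eq:L}
L\sum_Bh(B)\zeta_B=\sum_{e=(x,B)}\nabla h(e)\,\hj_x\,\zeta_B .
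\end{equation}
Applying this to $L$ and to $L^*$ we obtain two facts.
\begin{itemize}
\item[(F1)] $L$ and $L^*$ annihilate every kernel that depends only on $|B|$.
\item[(F2)] The matrix elements of $L$ between sets $B\ne B'$ are bounded. They vanish unless $B\triangle B'$ lies both in a window meeting $B$ and in a window meeting $B'$.
\end{itemize}
By (F1) the degree-one part of $\HH_0$ plays no role. From now on, kernels in $\HH_0$ vanish on singletons.

Taking the expectation of $\hj_0$ at density $\rho+\sqrt\chi\,s$ and expanding in $s$ gives
\begin{equation}\label{eq:charges}
\sum_{|C|=1}\hj(C)=c,\qquad\sum_{|C|=2}\hj(C)=0,\qquad\sum_{|C|=3}\hj(C)=g:=\frac{\chi j'''(\rho)}6 .
\end{equation}
Define the local kernel $J\in\HH_0$ by $J(B)=\sum_x\hj(B-x)$ for $|B|\ge2$. Let $J^*$ be its counterpart for $L^*$, for which $g$ is replaced by $-g$.

Set $q=e^{-ik}-1$, let $\tL=L-cq$ on $\HH_k$, and let $(M_kh)(B)=e^{-ik\min B}h(B)$. Then
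\begin{equation}\label{eq:Le}
\tL e_k=qM_kJ+O(k^2),\qquad \tL^*e_k=qM_kJ^*+O(k^2),
\end{equation}
where the errors are supported on sets of diameter at most $C_0$.

\subsection{The main estimates}

Given a large time $T$, put
\[
\lambda=\frac1T,\qquad \ell=\frac12\log T,\qquad\tn{w}^2=\cE(w)+\lambda\|w\|^2 .
\]
In $\HH_0$ define the real kernels
\[
u=(\lambda-L)^{-1}J,\qquad u^*=(\lambda-L^*)^{-1}J^*,
\]
and the numbers
\[
D=-\la J^*,u\ra=-\la u^*,J\ra,\qquad E=1+\tn{u}^2+\tn{u^*}^2 .
\]
All $o(\cdot)$ terms refer to $T\to\infty$.

\begin{proposition}[Green--Kubo asymptotics]\label{prop:GK}
We have $D=\sD(T)\big(1+O(1/\log\log T)\big)$ and $E\asymp D$.
\end{proposition}

\begin{proposition}[Approximate eigenfunctions]\label{prop:corr}
We have $\lambda\|u\|^2+\lambda\|u^*\|^2=o(D)$. Moreover there are real local kernels $\varphi,\varphi'\in\HH_0$, depending on $T$, with the following properties.
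\begin{itemize}
\item[(a)] Let $U_k=e_k+qM_k\varphi$. For each fixed $K$, uniformly in $|k|\le K\sqrt{\lambda/D}$ and $w\in\HH_k$,
\[
\|U_k-e_k\|=o(1),\qquad|\la w,(\tL+Dk^2)U_k\ra|\le o(1)\,\sqrt\lambda\,\tn{w}.
\]
\item[(b)] The kernel $\varphi'$ is supported on sets with at most $\ell^{9/16}$ points and diameter at most $\exp(\ell-\ell^{4/5})$. It satisfies $\tn{\varphi'}^2\lesssim D$ and $\tn{\varphi-\varphi'}^2=o(D)$.
\end{itemize}
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have
\[
\la e_k,e^{T\tL}e_k\ra=1+T\la e_k,\tL e_k\ra+\int_0^T(T-s)\la\tL^*e_k,e^{s\tL}\tL e_k\ra\,ds .
\]
Insert~\eqref{eq:Le} and compare the terms of order $k^2$ with~\eqref{eq:SF}, at fixed $T$. This gives the Green--Kubo formula
\[
\sigma^2(T)=O(T)-2\int_0^T(T-s)\la J^*,P_sJ\ra\,ds .
\]
Since $J=(\lambda-L)u$ and $\lambda T=1$,
\[
\int_0^T(T-s)P_sJ\,ds=Tu-\lambda\int_0^TsP_su\,ds .
\]
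Pair this with $J^*=(\lambda-L^*)u^*$ and integrate the second term by parts in $s$. The result is $-TD+O(\|u\|\,\|u^*\|)$. By the two propositions, \eqref{eq:var} follows.

For~\eqref{eq:gauss}, let $k=\kappa/\sqrt{T\sD(T)}$ and $w_s=e^{s\tL^*}e_k$. Since $cq=-ick+O(k^2)$ and $k^2T\to0$, the energy identity gives $\|w_s\|\lesssim1$ and $\int_0^T\tn{w_s}^2ds\lesssim1$. By Proposition~\ref{prop:corr}(a),
\[
\Big|\frac d{ds}\Big(e^{Dk^2s}\la w_s,U_k\ra\Big)\Big|\le o(1)\sqrt\lambda\,\tn{w_s}.
\]
Integration over $[0,T]$ gives $e^{ickT}\la e_k,P_Te_k\ra=e^{-Dk^2T}+o(1)$, which is~\eqref{eq:gauss}.
\end{proof}

The idea behind Proposition~\ref{prop:GK} is as follows. Three points have two relative coordinates. Hence $u_3$ resembles a planar Green function, and it has a mean value on each logarithmic scale $z$. Let $d(z)$ be the contribution to $D$ of the scales below $z$, and $d^*(z)$ the same quantity for $u^*$.

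Cutting $u$ off just below scale $z$ yields a corrector (Section~\ref{sec:corr}). With this corrector attached, a point of the kernel diffuses with diffusivity $d(z)$. Testing the equation for $u^*$ against such a function gives
\[
d(z)\big(d^*(z+1)-d^*(z)\big)\approx m:=\frac{\sqrt3\,g^2}{\pi}.
\]
The same relation holds with $d$ and $d^*$ exchanged. Their sum telescopes to $D^2\approx2m\ell=\sD(T)^2$ (Section~\ref{sec:GK}).

The cutoffs are affordable because $L$ satisfies a sector condition whose constant is only linear in the degree. We prove this first.

\section{Estimates on the generator}

For $B=\{b_1<\dots<b_n\}$ let $\gamma_i=b_{i+1}-b_i-1\geq0$ be the \emph{gaps}. Let $\mathfrak t(B)$ be the number of $i$ with $b_{i+2}-b_i\le C_0$, and set
\[
\|h\|_{\rm tr}^2=\sum_{\diam B\le Ce^\ell}\mathfrak t(B)|h(B)|^2 .
\]
We use the classical trace and Hardy inequalities on the boxes $\Gamma_R=\{0,\dots,R\}^d$, for $1\le R\le R'$:
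\begin{align}
\sum_{\Gamma_R}|F|^2&\lesssim\Big(\frac R{R'}\Big)^d\sum_{\Gamma_{R'}}|F|^2+c_d\sum_{\Gamma_{R'}}|\nabla F|^2&&(d=1,2),\label{eq:trace}\\
\sum_{\gamma\in\Gamma_R}\frac{|F(\gamma)|^2}{1+|\gamma|^2}&\lesssim\frac R{R'^3}\sum_{\Gamma_{R'}}|F|^2+\sum_{\Gamma_{R'}}|\nabla F|^2&&(d=3).\label{eq:hardy}
\end{align}
Here $c_1=RR'$ and $c_2=R^2\log(2R'/R)$.

\begin{lemma}\label{lem:hardy}
Let $h\in\HH_k$ have degree $n\ge4$, and let $1\le R\le R'$. Uniformly in $n$:
\begin{itemize}
\item[(a)] $\displaystyle\sum_{\diam B\le R}\frac{|h(B)|^2}{(\diam B)^2}\lesssim\cE(h;\diam\le CR')+\frac R{R'^3}\|h;\diam\le CR'\|^2$. In particular $\|h/\diam\|^2\lesssim\cE(h)$.
\item[(b)] $\|h;\ \diam\le R',\ \min_i\gamma_i\le R\|^2\lesssim n^2RR'\,\cE(h)$.
\item[(c)] $\|h\|_{\rm tr}^2\lesssim(\ell+n^2)\,\cE(h)$. This also holds for $n=3$ if $h$ is supported on sets of diameter at most $Ce^\ell$.
\end{itemize}
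\end{lemma}

\begin{proof}
Fix $b_1=0$, so that the gaps are free coordinates. Increasing $\gamma_i$ by one takes $n-i$ moves, each by a different point. The corresponding difference operator $\partial_i$ therefore satisfies $\|\partial_ih\|^2\le(n-i)\cE(h)$.

Part (a) is~\eqref{eq:hardy} in the last three gaps. For (b), apply~\eqref{eq:trace} with $d=1$ to each gap and bound the first term by (a).

For (c), consider the triple $b_i,b_{i+1},b_{i+2}$ and a further point next to it, say $b_{i+3}$. Fix $s=\gamma_i+\gamma_{i+1}+\gamma_{i+2}\le Ce^\ell$, and move only $b_{i+1}$ and $b_{i+2}$. These two points explore a triangle of side $s$. By~\eqref{eq:trace} with $d=2$, the sum of $|h|^2$ over $\gamma_i,\gamma_{i+1}\le C_0$ is at most a constant times
\[
\ell\cdot(\text{energy of $h$ on the triangle})+(1+s)^{-2}\sum_{\rm triangle}|h|^2 .
\]
Summed over everything else, including $i$, the first terms give $C\ell\,\cE(h)$. By~\eqref{eq:hardy} in the three gaps, the second terms give $C\sum_i\|\partial_ih\|^2\le Cn^2\cE(h)$. The case $n=3$ follows directly from~\eqref{eq:trace} and the Poincar\'e inequality.
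\end{proof}

\begin{lemma}[Sector estimate]\label{lem:sector}
\leavevmode
\begin{itemize}
\item[(a)] Let $f,h\in\HH_k$ have degrees $n'$ and $n$, and be supported on sets of diameter at most $Ce^\ell$. Then
\[
|\la f,\tL h\ra|\lesssim(\sqrt\ell+n)\,\cE(f)^{1/2}\cE(h)^{1/2},
\]
and the left side vanishes if $|n-n'|>C_0$.
\item[(b)] Let $h\in\HH_0$ be local, of degree three, and constant on the sets of diameter at most $2C_0$. Then $|\la f,Lh\ra|\lesssim\cE(f)^{1/2}\cE(h)^{1/2}$ for every $f\in\HH_0$ of degree two or three.
\end{itemize}
\end{lemma}

\begin{proof}
By~\eqref{eq:L}, $\la f,Lh\ra=\sum_e\overline{Kf(e)}\,\nabla h(e)$, where
\begin{equation}\label{eq:K}
Kf(x,B)=\sum_{C\subset W_x}\EE\big[\zeta_C\,\hj_x\,\zeta_{B\cap W_x}\big]\,f\big((B\setminus W_x)\cup C\big).
\end{equation}
The terms with $|C|\ge3$ contribute at most a constant times $\|f\|_{\rm tr}$ to the $\ell^2$ norm of $Kf$.

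\emph{Case $n'>n$.} The only other terms have $|C|=2$ and $B\cap W_x=\emptyset$. By~\eqref{eq:charges} their coefficients sum to zero, so they form a combination of gradients of $f$ inside $W_x$. Thus, over the edges of diameter at most $Ce^\ell$,
\begin{equation}\label{eq:Kplus}
\sum_e|Kf(e)|^2\lesssim\|f\|_{\rm tr}^2+\cE(f).
\end{equation}
Lemma~\ref{lem:hardy}(c) gives the claim. The case $n'<n$ follows by passing to $L^*$.

\emph{Case $n'=n$.} Let $\alpha(e)$ be $\nabla h(e)$ times the average of $\bar f$ over the two ends of $e$. In the terms with $|C|\le2$, replace the value of $f$ by this average. This costs only gradients of $f$ inside $W_x$. Hence, up to an error $O\big((\|f\|_{\rm tr}+\cE(f)^{1/2})\,\cE(h)^{1/2}\big)$,
\[
\la f,Lh\ra=\sum_{e=(x,B)}\Big(c+\sum_{y\in B}\beta(y-x)\Big)\alpha(e),
\]
with a fixed, finitely supported function $\beta$ on $\Z\setminus\{0,1\}$.

For $k=0$, $n=2$ and $f\equiv1$ this formula has no error, and its left side is zero by (F1). Taking $h=\mathbf 1\{\diam<p\}$ shows that $\beta(p)=\beta(1-p)$ for $p\ge2$. It therefore suffices to bound
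\[
\Sigma_0=\sum_e\alpha(e)-q\la f,h\ra,\qquad
\Sigma_p=\sum_{e=(x,B)}\big(\mathbf 1_{x+p\in B}+\mathbf 1_{x+1-p\in B}\big)\alpha(e)\quad(p\ge2).
\]

For $\Sigma_0$, join $B$ to $B+1$ by moving its points one at a time, starting with the rightmost. Every edge lies on exactly one of these paths. The sum of $\nabla h$ along the path is $qh(B)$. The values of $f$ on the path differ from $f(B)$ by at most the sum of $|\nabla f|$ along it. Hence $|\Sigma_0|\le n\,\cE(f)^{1/2}\cE(h)^{1/2}$.

For $\Sigma_p$, consider the squares formed by one point moving across $\{x,x+1\}$ and another across $\{y,y+1\}$, with $y-x\ge p$. The circulation of $\alpha$ around a square is at most $\sum|\nabla f|\cdot\sum|\nabla h|$, with both sums over its four edges. In the sum of all these circulations, the coefficient of $\alpha(x,B)$ is
\[
\sum_{y\ge x+p}(\mathbf 1_{y\in B}-\mathbf 1_{y+1\in B})+\sum_{y\le x-p}(\mathbf 1_{y+1\in B}-\mathbf 1_{y\in B})=\mathbf 1_{x+p\in B}+\mathbf 1_{x+1-p\in B}.
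\]
So the sum equals $\Sigma_p$. Each edge lies in at most $2n$ squares, whence $|\Sigma_p|\lesssim n\,\cE(f)^{1/2}\cE(h)^{1/2}$. This proves (a).

In (b), if $f$ has degree three, the terms controlled above by $\|f\|_{\rm tr}$ are multiplied by $\nabla h(e)=0$. If $f$ has degree two, use (F1) to subtract from $h$ its value on small sets. This makes $\|h\|_{\rm tr}=0$, and we apply~\eqref{eq:Kplus} to $L^*$.
\end{proof}

Call $B$ a \emph{three-cluster set} if it is a union of non-empty sets $B_1<B_2<B_3$ whose mutual distances exceed $10(C_0+\max_i\diam B_i)$. For such a set put $X_i=\min B_{i+1}-\min B_i$, $i=1,2$. Write $\|h\|_R^2=\cE(h)+R^{-2}\|h\|^2$.

\begin{lemma}[Commutators]\label{lem:comm}
Let $R\ge1$. Let $f,h\in\HH_0$ be supported on sets with at most $2\ell$ points and diameter at most $Ce^\ell$.
\begin{itemize}
\item[(a)] If $|k|\le1/R$, then $|\la M_kf,\tL M_kh\ra-\la f,Lh\ra|\lesssim\ell\,|k|R\,\|f\|_R\|h\|_R$.
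\item[(b)] If $f$ and $h$ are supported on three-cluster sets, then $|\la f,[L,X_i]h\ra|\lesssim\ell R\,\|f\|_R\|h\|_R$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $F(t)=\la M_tf,\tL M_th\ra$ in case (a), and $F(t)=\la e^{-itX_i}f,Le^{-itX_i}h\ra$ in case (b). From any set, only a bounded number of moves change $\min B$ or $X_i$. Lemma~\ref{lem:sector}(a) therefore gives $|F(t)|\lesssim\ell\|f\|_R\|h\|_R$ for $|t|\le1/R$.

By (F2), the double commutator of $L$ with $\min B$ or $X_i$ has a bounded number of bounded entries in each row and column. So $|F''|\lesssim\|f\|\,\|h\|\le R^2\|f\|_R\|h\|_R$. Taylor's formula at $t=1/R$ now gives $|F'(0)|\lesssim\ell R\|f\|_R\|h\|_R$, and both claims follow.
\end{proof}

\section{Local correctors}\label{sec:corr}

In this section kernels are real and translation invariant. For $b\in\R^3$ let $Q(b)$ be the Euclidean distance from $b$ to the diagonal. For three-point sets we have $Q\asymp\diam$. Fix a smooth probability density $\varsigma$ supported in $(0,1)$ and a large integer $i_0$.

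For $i\geq i_0$, let $a_i(w)$ be the mean of $w_3$ with weights proportional to $Q^{-2}\varsigma(\log Q-i)$. Let $\mathbf a_i(w)$ be the kernel that equals $a_i(w)$ in degree three, equals the mean of $w_2$ over $e^i\le\diam\le e^{i+1}$ in degree two, and vanishes in other degrees.

Let $\theta_i=\min\{1,(i+1-\log\diam)_+\}$ for $i\ge i_0$, and $\theta_{i_0-1}=0$. Define the pieces
\[
w^i=\theta_i\big(w-\mathbf a_i(w)\big)-\theta_{i-1}\big(w-\mathbf a_{i-1}(w)\big),\qquad i\geq i_0 .
\]
They satisfy $\sum_{i'\le i}w^{i'}=\theta_i(w-\mathbf a_i(w))$. The piece $w^i$ vanishes for $\diam\ge e^{i+1}$. If $i>i_0$, it depends only on $|B|$ for $\diam\le e^{i-1}$. By (F1) and (F2), for any two kernels $w$ and $v$,
\begin{equation}\label{eq:band}
\la w^i,Lv^{i'}\ra=0\qquad\text{if }|i-i'|>C .
\end{equation}

Let $A_i=\{e^{i-C_1}\le\diam\le e^{i+C_1}\}$, with a large constant $C_1>i_0$, and put
\[
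\mu_i(w)=\cE(w;A_i)+e^{-2i}\|w_{\ge4};A_i\|^2 .
\]
The Poincar\'e inequality on $A_i$, in degrees two and three, gives
\begin{equation}\label{eq:mu}
\cE(w^i)+e^{-2i}\|w^i\|^2+|a_{i+1}(w)-a_i(w)|^2\lesssim\mu_i(w),\qquad|a_i(w)|\lesssim e^{-i}\|w_3;A_i\| .
\end{equation}
By Lemma~\ref{lem:hardy}(a), $\sum_i\mu_i(w)\lesssim\cE(w)$ for $w\in\HH_0$. By~\eqref{eq:charges},
\begin{equation}\label{eq:Jw}
\la J,w\ra=g\,a_{i_0}(w)+O(\cE(w)^{1/2}),\qquad\la J^*,w\ra=-g\,a_{i_0}(w)+O(\cE(w)^{1/2}).
\end{equation}
Since $|a_\ell(w)|\lesssim\sqrt\lambda\|w\|$, it follows that $|\la J,w\ra|\lesssim\sqrt\ell\,\tn{w}$. The energy identity gives $\la J,u\ra\asymp\tn{u}^2$, and likewise for $u^*$. Therefore
\begin{equation}\label{eq:apriori}
E\lesssim\ell,\qquad D=\la J,u\ra+O(\sqrt E)=\la J^*,u^*\ra+O(\sqrt E),\qquad E\asymp1+|D| .
\end{equation}

We now cut $u$ off in diameter and in degree. Take integers $y\le\ell$ and $\Delta\ge1$ with $y-\Delta\ge i_0+C$, and a number $2\le\Omega\le\sqrt\ell$. Let $\vartheta_n$ equal $1$ for $n\le\sqrt\ell$, equal $0$ for $n\ge\Omega\sqrt\ell$, and be linear in $\log n$ in between. Let $\vartheta$ denote multiplication by $\vartheta_{|B|}$. Define
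\begin{equation}\label{eq:phi}
\varphi=\frac{\vartheta}{\Delta}\sum_{i=y-\Delta}^{y-1}\theta_i\big(u-\mathbf a_i(u)\big),\qquad\bar a(w)=\frac1\Delta\sum_{i=y-\Delta}^{y-1}a_i(w).
\end{equation}
Then $\varphi$ is supported on sets with at most $\Omega\sqrt\ell$ points and diameter at most $e^y$. By~\eqref{eq:mu} and~\eqref{eq:charges},
\begin{equation}\label{eq:phibounds}
\cE(\varphi)+e^{-2y}\|\varphi\|^2\lesssim E,\qquad-\la J^*,\varphi\ra=D-g\,\bar a(u).
\end{equation}

\begin{lemma}\label{lem:cut}
For every kernel $w$,
\[
\big|\la w,J+L\varphi\ra-g\,\bar a(w)\big|\lesssim\epsilon\Big(\sum_{i\le y+C}\mu_i(w)\Big)^{1/2},
\]
where
\[
\epsilon=\sqrt E\Big(\frac1{\log\Omega}+e^{y-\ell}\Big)+\frac{\Omega\sqrt\ell}{\Delta}\Big(\sum_{i=y-\Delta-C}^{y+C}\mu_i(u)\Big)^{1/2}.
\]
\end{lemma}

\begin{proof}
We have $\varphi=\sum_{i,n}\omega_i\vartheta_nu^i_n$, where $\omega_i$ decreases linearly from $1$ to $0$ on $[y-\Delta,y]$. Let $\tilde w=\sum_{i,n}\omega_i\vartheta_nw^i_n$. By (F1),
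\[
\la w,L\varphi\ra-\la\tilde w,Lu\ra=\sum_{i,i',n,n'}(\omega_i\vartheta_n-\omega_{i'}\vartheta_{n'})\,\la w^{i'}_{n'},Lu^i_n\ra .
\]
By~\eqref{eq:band} and Lemma~\ref{lem:sector}(a), only terms with $|i-i'|+|n-n'|\le C$, $i\le y+C$ and $n\le\Omega\sqrt\ell+C$ contribute. For these terms,
\[
(\sqrt\ell+n)|\vartheta_n-\vartheta_{n'}|\lesssim\frac1{\log\Omega},\qquad(\sqrt\ell+n)|\omega_i-\omega_{i'}|\lesssim\frac{\Omega\sqrt\ell}\Delta\,\mathbf 1_{i\ge y-\Delta-C}.
\]
Lemma~\ref{lem:sector}(a), \eqref{eq:mu} and Cauchy--Schwarz bound the sum as claimed.

Next, $\la\tilde w,Lu\ra=\lambda\la\tilde w,u\ra-\la\tilde w,J\ra$. On the support of $J$, the kernel $\tilde w$ is $w$ minus an average of the $\mathbf a_i(w)$. So $\la\tilde w,J\ra=\la w,J\ra-g\bar a(w)$ by~\eqref{eq:charges}. Finally $\lambda\|u\|\lesssim e^{-\ell}\sqrt E$, and $\|\tilde w\|\lesssim\sum_{i\le y}e^i\mu_i(w)^{1/2}$.
\end{proof}

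\section{Proof of Proposition~\ref{prop:GK}: Green--Kubo asymptotics}\label{sec:GK}

Take $\Delta=\ell^{1/4}$ and $\Omega=\ell^{1/16}$. In this section a quantity is \emph{negligible} if it is $O(\ell^Ce^{-\Delta/10})$. Recall that $E\lesssim\ell$. Define
\[
d(z)=D-g\,a_z(u),\qquad d^*(z)=D+g\,a_z(u^*),
\]
with increments $\delta_z=d(z+1)-d(z)$ and $\delta^*_z=d^*(z+1)-d^*(z)$. By~\eqref{eq:mu} and~\eqref{eq:Jw},
\begin{equation}\label{eq:dends}
\sum_z(\delta_z^2+\delta_z^{*2})\lesssim E,\qquad|d(i_0)|+|d^*(i_0)|+|d(\ell)-D|+|d^*(\ell)-D|\lesssim\sqrt E .
\end{equation}

\subsection{The test function at one scale}

Let $F$ be the smooth function with $F=1$ on $(-\infty,0]$ and $F'(s)=-\int_{s-1}^s\varsigma$. It vanishes on $[2,\infty)$. For an integer $z\in[3\Delta,\ell-\Delta]$ let
\[
f_z=F(\log Q-z),
\]
regarded both as a function on $\R^3$ and as a kernel of degree three. Let $\varphi$, $\bar a$ and $\epsilon_z$ be as in~\eqref{eq:phi} and Lemma~\ref{lem:cut}, with $y=z-\Delta$. Put $\bar d_z=D-g\bar a(u)$.

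\begin{lemma}\label{lem:scale}
Up to a negligible error,
\[
\bar d_z\,\delta^*_z=m+\frac{\sqrt3\,g}{\pi}\Big(-\la u^*_{\le3},Lf_z\ra+O\big((\epsilon_z+\sqrt\Delta)\,\mu_z(u^*)^{1/2}\big)\Big).
\]
\end{lemma}

\begin{proof}
Write $v=u^*$ and $f=f_z$. We use four radii,
\[
R_0=e^z,\qquad R_1=e^{z-\Delta/5},\qquad R_2=e^{z-2\Delta/5},\qquad R_3=e^{z-\Delta}.
\]
The corrector $\varphi$ lives on sets of diameter at most $R_3$.

Let $\upsilon$ be smooth, zero on $(-\infty,1]$ and one on $[2,\infty)$. For $i=1,2,3$ put
\[
\Theta_i(b)=\frac{\partial f}{\partial b_i}(b)\;\upsilon\Big(\frac{b_2-b_1}{R_1}\Big)\upsilon\Big(\frac{b_3-b_2}{R_1}\Big).
\]
Let $\nabla_if$ be the lattice gradient of $f$ in its $i$-th point. In $\ell^2$ over ordered triples modulo translations,
\begin{equation}\label{eq:Theta}
\begin{gathered}
\|\Theta_i\|\lesssim1,\qquad\|\Theta_i-\nabla_if\|\lesssim(R_1/R_0)^{1/2},\\
\|\nabla\Theta_i\|\lesssim(R_1R_0)^{-1/2},\qquad\|\nabla^2\Theta_i\|\lesssim R_1^{-3/2}R_0^{-1/2}.
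\end{gathered}
\end{equation}
The same bounds hold for suprema over bounded neighbourhoods.

For $h\in\HH_0$ supported on sets of diameter at most $CR_2$, define a kernel on three-cluster sets by
\[
Ih(B)=\sum_{i=1}^3\Theta_i(\min B_1,\min B_2,\min B_3)\,h^{(i)}(B).
\]
Here $h^{(i)}(B)=h(B_i)$ if the other two clusters are singletons, and $h^{(i)}(B)=0$ otherwise.

Our test function is $\Psi=f+I\varphi$. On the support of $J^*$ we have $f=1$ and $I\varphi=0$. The equation for $v$ therefore gives
\begin{equation}\label{eq:test}
-g=\la J^*,\Psi\ra=\lambda\la v,\Psi\ra-\la v,Lf\ra-\la v,LI\varphi\ra .
\end{equation}
The first term on the right is negligible, because $\|\Psi\|\lesssim R_0\sqrt E$ and $R_0\sqrt\lambda\le e^{-\Delta}$. We treat the other terms in five steps. The sign $\approx$ means equality up to a negligible error.

\smallskip
\emph{Step 1: $\la v_{\ge4},Lf\ra\approx\la v,IJ\ra$.}
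The left side is $\sum_eKv_{\ge4}(e)\nabla f(e)$, and only bounded degrees of $v$ enter. By~\eqref{eq:Kplus}, Lemma~\ref{lem:hardy}(c) and~\eqref{eq:Theta}, we may replace $\nabla_if$ by $\Theta_i$.

On the support of $\Theta_i$, the window of the moving point contains no other point. So the coefficients in~\eqref{eq:K} are $\hj(C-x)$. The resulting sum differs from $\la v,IJ\ra$ only in that $\Theta_i$ is evaluated at $x$ instead of $\min C$. By Lemma~\ref{lem:hardy}(b), the difference is at most a constant times $\|\nabla\Theta_i\|\sqrt{R_0E}\lesssim\sqrt{E/R_1}$.

\smallskip
\emph{Step 2: $\la v_{\le3},LI\varphi\ra\approx-\bar d_z\,\cE(v,f)$.}
By (F2), $LI\varphi$ has no part of degree two. Apply~\eqref{eq:L} to $L^*v_3$, and write $\hj^*$ for the current of $L^*$. A term can meet the support of $I\varphi$ only if the two fixed points are the singleton clusters. Hence
\[
\la L^*v_3,I\varphi\ra=\sum_{e=(x,B)}\nabla v_3(e)\sum_{|C|\ge2}\hj^*(C-x)\,\varphi(C)\,\Theta_i ,
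\]
where $i$ is the rank of $x$ in $B\cup\{x\}$, and $\Theta_i$ is evaluated at $B\cup\{\min C\}$.

Replacing $\min C$ by $x$ costs $\sqrt E\,\|\varphi\|\,\|\nabla\Theta_i\|\lesssim ER_3(R_1R_0)^{-1/2}$. The inner sum then equals $\la J^*,\varphi\ra\Theta_i=-\bar d_z\Theta_i$. Since $|\bar d_z|\lesssim\ell$, we may finally replace $\Theta_i$ by $\nabla_if$.

\smallskip
\emph{Step 3: $\la v_{\ge4},LI\varphi\ra\approx\la v,IL\varphi\ra$.}
On separated clusters $L$ obeys the Leibniz rule, and it annihilates the constant kernel of degree one. Thus $L\varphi^{(i)}=(L\varphi)^{(i)}$ near the support of $\Theta_i$. The difference of the two sides is therefore $\sum_i\la v_{\ge4},[L,\Theta_i]\varphi^{(i)}\ra$.

In this expression we may replace $v_{\geq4}$ by a kernel $\tilde v$ obtained as follows. Keep only the degrees up to $2\ell$. Then multiply by a $(C/R_3)$-Lipschitz cutoff, depending on the minima and diameters of the clusters, that is supported on three-cluster sets with $\diam B_i\le4R_3$ and $\diam B\le CR_0$.

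Such a set with at least four points has a gap at most $4R_3$. Lemma~\ref{lem:hardy}(b) gives
\[
\|\tilde v\|\lesssim\ell^C(R_3R_0)^{1/2},\qquad\|\tilde v\|_{R_3}\lesssim\ell^C(R_0/R_3)^{1/2}.
\]
Expand $\Theta_i$ to first order in $(X_1,X_2)$. By (F2),
\[
\la\tilde v,[L,\Theta_i]\varphi^{(i)}\ra=\sum_{l=1}^2\big\la\tilde v,[L,X_l]\big((\partial_{X_l}\Theta_i)\,\varphi^{(i)}\big)\big\ra+O\big(\|\tilde v\|\,\|\nabla^2\Theta_i\|\,\|\varphi\|\big).
\]
The remainder is $O(\ell^C(R_3/R_1)^{3/2})$. By~\eqref{eq:phibounds} and~\eqref{eq:Theta},
\[
\|(\partial_{X_l}\Theta_i)\varphi^{(i)}\|_{R_3}\lesssim\sqrt E\,(R_1R_0)^{-1/2}.
\]
So Lemma~\ref{lem:comm}(b) bounds the commutator terms by $\ell^C(R_3/R_1)^{1/2}$.

\smallskip
\emph{Step 4: the residual $\la v,I(J+L\varphi)\ra$.}
This equals $\la w,J+L\varphi\ra$ with $w=I^*v$. Explicitly, $w(C)$ is the sum of $\Theta_i\,v(C\cup\{b,b'\})$ over $i$ and over the two singleton clusters $b,b'$. We need $w$ only for $2\le|C|\le2\ell$ and $\diam C\le CR_2$. On these sets, Cauchy--Schwarz, \eqref{eq:Theta} and Lemma~\ref{lem:hardy}(b) give
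\[
\|w\|^2\lesssim\ell^CR_2R_0,\qquad\cE(w)\lesssim\mu_z(v)+\ell^CR_2/R_1 .
\]
The last term comes from the moves that change $\min C$. By Lemma~\ref{lem:hardy}(a), with radii $CR_3$ and $R_2$,
\[
\sum_{i\le y+C}\mu_i(w)\lesssim\mu_z(v)+\ell^C\Big(\frac{R_2}{R_1}+\frac{R_3R_0}{R_2^2}\Big)\lesssim\mu_z(v)+\ell^Ce^{-\Delta/5}.
\]

For $z-2\Delta\le i\le z-\Delta$, the mean $a_i(w)$ involves $v_5$ on sets of diameter of order $R_0$ with two gaps at most $Ce^i$. Apply~\eqref{eq:trace} with $d=2$ to those two gaps. Together with~\eqref{eq:mu} this gives
\[
|a_i(w)|^2\lesssim e^{-2i}\|w_3;A_i\|^2\lesssim\Delta\,\mu_z(v).
\]
By Lemma~\ref{lem:cut}, the residual is $O\big((\epsilon_z+\sqrt\Delta)\mu_z(v)^{1/2}\big)$ plus a negligible term.

\smallskip
\emph{Step 5: evaluation of $\cE(v,f)$.}
Since $\log Q$ is harmonic on $\R^3$ off the diagonal,
\[
-\sum_i\frac{\partial^2f}{\partial b_i^2}=Q^{-2}\big[\varsigma(\log Q-z)-\varsigma(\log Q-z-1)\big].
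\]
The graph Laplacian of the kernel $f$ differs from the continuum one by $O(R_0^{-4})$ when both gaps are positive. It differs by $O(R_0^{-2})$ when a gap is zero, because $f$ is symmetric. The difference thus has norm $O(R_0^{-3/2})$, while $\|v_3;A_z\|\lesssim\ell R_0$ by~\eqref{eq:mu}.

The projection of $\Z^3$ along the diagonal has density $\sqrt3$, and ordered triples fill a wedge of angle $\pi/3$. Therefore $\sum_BQ^{-2}\varsigma(\log Q-z)=\pi/\sqrt3+O(R_0^{-1})$, and
\[
\cE(v,f)\approx\frac\pi{\sqrt3}\big(a_z(v)-a_{z+1}(v)\big)=-\frac{\pi}{\sqrt3\,g}\,\delta_z^* .
\]
Inserting the five steps into~\eqref{eq:test} proves the lemma.
\end{proof}

\subsection{Summation over scales}

Sum Lemma~\ref{lem:scale} over $3\Delta\le z<y$, where $y\le\ell-\Delta$. There are three errors to estimate.

First, $\cE(\sum_zf_z)\lesssim\ell$. So Lemma~\ref{lem:sector}(b) gives $|\sum_z\la u^*_{\le3},Lf_z\ra|\lesssim\sqrt{\ell E}$.

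Second,
\[
\sum_z\epsilon_z^2\lesssim\frac{\ell E}{\log^2\ell}+\frac{\Omega^2\ell E}{\Delta}\lesssim\frac{\ell E}{\log^2\ell},\qquad\sum_z\mu_z(u^*)\lesssim E .
\]
By Cauchy--Schwarz, the $O(\cdot)$ terms in the lemma add up to $O(\mathcal R)$, where
\[
\mathcal R=\frac{\sqrt\ell\,E}{\log\ell}+\ell^{5/8}\sqrt E .
\]

Third, $|\bar d_z-d(z)|\le\sum_{i=z-2\Delta}^{z}|\delta_i|$. By~\eqref{eq:dends}, replacing $\bar d_z$ by $d(z)$ costs $O(\Delta E)=O(\mathcal R)$. Thus
\[
\sum_{z=3\Delta}^{y-1}d(z)\,\delta_z^*=my+O(\mathcal R).
\]

Exchanging $L$ and $L^*$ gives the same formula for $\sum_zd^*(z)\delta_z$. Add the two formulas and use
\[
d(z+1)d^*(z+1)-d(z)d^*(z)=d(z)\delta^*_z+d^*(z)\delta_z+\delta_z\delta_z^* .
\]
By~\eqref{eq:dends}, $\sum_z|\delta_z\delta_z^*|\lesssim E$ and $|d(3\Delta)d^*(3\Delta)|\lesssim\Delta E$. We obtain
\begin{equation}\label{eq:product}
d(y)\,d^*(y)=2my+O(\mathcal R),\qquad3\Delta\le y\le\ell-\Delta .
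\end{equation}

At $y=\ell-\Delta$ both factors equal $D+O(\sqrt{\Delta E})$. Hence
\[
D^2=2m\ell+O\big(\mathcal R+\ell^{1/8}E^{3/2}\big).
\]
Since $E\asymp1+|D|$, this forces $E\lesssim\sqrt\ell$, and then $D^2=2m\ell\,(1+O(1/\log\ell))$. By~\eqref{eq:apriori}, $D\ge-C\sqrt E$, so $D$ is positive for large $T$. Finally,
\[
2m\ell=\frac{\sqrt3}\pi\,\frac{\chi^2j'''(\rho)^2}{36}\,\log T=\sD(T)^2 .
\]
This proves Proposition~\ref{prop:GK}.\qed

\section{Proof of Proposition~\ref{prop:corr}: approximate eigenfunctions}

We now know that $E\asymp D\asymp\sqrt\ell$. We first show that the largest scales carry little of the energy of $u$. This allows us to cut off very close to the scale $\ell$.

\subsection{The corrector $\varphi'$}

Keep $\Delta=\ell^{1/4}$ and $\Omega=\ell^{1/16}$. By the pigeonhole principle there is $y\in[\ell-\ell^{9/10},\,\ell-2\ell^{4/5}]$ with
\[
\sum_{i=y-\Delta-C}^{y+C}\big(\mu_i(u)+\mu_i(u^*)\big)\lesssim E\Delta\,\ell^{-9/10}.
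\]
Let $\varphi'$ be the corrector~\eqref{eq:phi} for this $y$. In Lemma~\ref{lem:cut} we then have
\[
\epsilon^2\lesssim E\big((\log\ell)^{-2}+\ell^{-1/40}\big)=o(D).
\]

Since $\varphi'$ vanishes beyond scale $y$, \eqref{eq:mu} gives $|\bar a(\varphi')|\lesssim\sqrt{\Delta E}=o(D)$. Also $g\bar a(u)=D-d(y)+o(D)$. Apply Lemma~\ref{lem:cut} with $w=\varphi'$ and with $w=u-\varphi'$. Using~\eqref{eq:apriori} and~\eqref{eq:phibounds} we find
\begin{align*}
0&\le-\la\varphi',L\varphi'\ra=\la\varphi',J\ra+o(D)=d(y)+o(D),\\
\tn{u-\varphi'}^2&\lesssim\la u-\varphi',J+L\varphi'-\lambda\varphi'\ra=D-d(y)+o(D).
\end{align*}
So $-o(D)\le d(y)\le D+o(D)$, and by symmetry the same holds for $d^*(y)$. By~\eqref{eq:product}, the product of these two numbers is $D^2(1+o(1))$. Hence both are $D+o(D)$, and
\begin{equation}\label{eq:close}
\tn{u-\varphi'}^2=o(D).
\end{equation}

Now $\lambda\|\varphi'\|^2=o(1)$, and $\varphi'$ vanishes on $A_i$ for $i\ge\ell-\ell^{4/5}$. It follows from~\eqref{eq:close} that
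\begin{equation}\label{eq:top}
\lambda\|u\|^2=o(D),\qquad\sum_{i\ge\ell-\ell^{4/5}}\mu_i(u)=o(D).
\end{equation}
The same argument applies to $u^*$.

\subsection{The corrector $\varphi$}

Let $\varphi$ be given by~\eqref{eq:phi} with
\[
\Delta=\varepsilon\sqrt\ell,\qquad y=\ell-\Delta,\qquad\Omega=1/\varepsilon .
\]
Here $\varepsilon=\varepsilon(\ell)\ge\ell^{-1/4}$ tends to zero slowly enough that, by~\eqref{eq:top}, the number $\epsilon$ of Lemma~\ref{lem:cut} is $o(\sqrt D)$. By~\eqref{eq:mu}, $|\bar a(w)|\lesssim\sqrt\Delta\,\tn{w}$, and $\Delta=o(D)$. Therefore
\begin{equation}\label{eq:res}
|\la w,J+L\varphi\ra|\le o(\sqrt D)\,\tn{w}\qquad(w\in\HH_0).
\end{equation}

Put $R=e^y$. Then $\sqrt\lambda\|\varphi\|\lesssim e^{-\Delta}\sqrt D$. Test the identity $(\lambda-L)(u-\varphi)=J+L\varphi-\lambda\varphi$ against $u-\varphi$ and against $u^*$. This gives
\begin{equation}\label{eq:drift}
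\tn{u-\varphi}^2=o(D),\qquad\la J^*,\varphi\ra=-D+o(D).
\end{equation}
Together with~\eqref{eq:close}, this proves part (b).

For part (a), let $|k|\le K\sqrt{\lambda/D}$. Constants may now depend on $K$. First, $\|U_k-e_k\|\lesssim|k|R\sqrt D\lesssim e^{-\Delta}$. By~\eqref{eq:Le},
\[
(\tL+Dk^2)U_k=q\big(M_kJ+\tL M_k\varphi\big)+Dk^2e_k+\text{(a kernel of norm $o(\lambda)$)}.
\]
Consider the component along $e_k$. By~\eqref{eq:Le} and~\eqref{eq:drift},
\[
q\la e_k,\tL M_k\varphi\ra=|q|^2\la J^*,\varphi\ra+O(|k|^3\|\varphi\|)=-Dk^2+o(\lambda).
\]
So this component is $o(\lambda)$.

It remains to test against kernels $M_kw$ with $w\in\HH_0$. We have $\tn{w}\lesssim\tn{M_kw}$, because $k^2\lesssim\lambda$. Let $\tilde w$ be $w$ restricted to degrees at most $2\ell$ and multiplied by $\theta_{y+C}$. By~\eqref{eq:trace} with $d=1$, applied to the last gap with $R'=e^\ell$,
\[
\|\tilde w\|_R\lesssim(e^\ell/R)^{1/2}\,\tn{w}.
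\]
Lemma~\ref{lem:comm}(a) then gives
\[
|\la M_kw,\tL M_k\varphi\ra-\la w,L\varphi\ra|\lesssim\ell\,|k|R\,(e^\ell/R)^{1/2}\sqrt D\,\tn{w}\lesssim\ell\,e^{-\Delta/2}\,\tn{w}.
\]
Combining this with~\eqref{eq:res} and $|q|\sqrt D\lesssim\sqrt\lambda$ proves (a).\qed

\section{Proof of Theorem~\ref{thm:field}}

The variance of $Y_s^T(a)$ is a Riemann sum for $\|a\|_{L^2}^2$. By approximation, it suffices to treat real $a$ whose Fourier transform is smooth and compactly supported.

Fix $s_1<s_2$. For $t\in[Ts_1,Ts_2]$ define $\alpha_t(x)=\int\hat\alpha_t(k)e^{-ikx}dk$ by
\[
\alpha_{Ts_2}(x)=M^{-1/2}a\Big(\frac{x-cTs_2}{M}\Big),\qquad\partial_t\hat\alpha_t=(Dk^2-cq)\,\hat\alpha_t .
\]
Let $U_t$ be the function in $L^2(\nu_\rho)$ with kernel $\int\hat\alpha_t(k)U_k\,dk$, that is,
\[
U_t=\sum_x\alpha_t(x)\zeta_x+\sum_B\big(\alpha_t(\min B+1)-\alpha_t(\min B)\big)\,\varphi(B)\,\zeta_B .
\]
By Proposition~\ref{prop:corr}(a) and Plancherel's theorem, the second sum is $o(1)$ in $L^2(\nu_\rho)$. For the same reason, $V_t=(\partial_t+L)U_t$ satisfies
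\[
|\EE[wV_t]|^2\le o(\lambda)\,\EE[w(\lambda-L)w]\qquad\text{for all real local }w .
\]

We use the Kipnis--Varadhan inequality for time-dependent functions \cite{CLO01,KLO12}. It states that a bound of this form with constant $\delta$ implies that the integral of $V_t(\eta(t))$ over a time interval of length $t_0$ has second moment at most $C\delta\,t_0(1+\lambda t_0)$. Here $\delta=o(\lambda)$ and $t_0=O(1/\lambda)$. Dynkin's formula therefore gives, in $L^2$,
\begin{equation}\label{eq:mart}
Y^T_{s_2}(a)=Y^T_{s_1}\big(e^{(s_2-s_1)\partial_x^2}a\big)+\mathcal M+o(1),
\end{equation}
where $\mathcal M$ is the increment over $[Ts_1,Ts_2]$ of the martingale associated with $U_t$.

Let $U'_t$ be defined like $U_t$, with $\varphi'$ in place of $\varphi$. The two martingale increments differ in mean square by $O(TM^{-2}\tn{\varphi-\varphi'}^2)=o(1)$. So we may take $\mathcal M$ to be the one associated with $U_t'$.

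Let $G_x(\eta)=U'_t(\eta^{x,x+1})-U'_t(\eta)$, and put $R=\exp(\ell-\ell^{4/5})$ and $N=\ell^{9/16}$. Each $G_x$ is a polynomial of degree at most $N$ in the variables within distance $CR$ of $x$. Since $a$ is a Schwartz function,
\[
\sum_x(\EE G_x^2)^2\lesssim\ell^CM^{-5},
\]
with a constant depending on $a$. Bonami's inequality for polynomials in independent variables gives $\EE G_x^4\le C^N(\EE G_x^2)^2$. Since $T\le M^2$, we obtain
\[
T^2\,\mathrm{Var}\Big(\sum_xr(\tau_x\eta)G_x^2\Big)\lesssim\ell^CC^N\frac RM\to0,\qquad T\sum_x\EE G_x^4\to0 .
\]

Thus the predictable quadratic variation of the martingale concentrates at its mean, and the Lyapunov condition holds. By~\eqref{eq:mart} and stationarity, that mean converges to $\|a\|^2_{L^2}-\|e^{(s_2-s_1)\partial_x^2}a\|^2_{L^2}$. By the martingale central limit theorem, $\mathcal M$ is asymptotically Gaussian with this variance and independent of the process up to time $Ts_1$.

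At a fixed time the field converges to white noise. So~\eqref{eq:mart} identifies the transition kernel of the Ornstein--Uhlenbeck process. Induction on the number of times completes the proof.\qed

\end{document}
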